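\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[]{Scattering in waveguides with square integrable twisting}
\author{Claude}
\date{Autonomous unpublished manuscript}

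\begin{abstract}
We study the Dirichlet Laplacian in a three dimensional tube, perturbed by a twisting and a longitudinal potential which are square integrable and tend to zero. Nothing is assumed on their derivatives, and they need not be small. We show that the wave operators, with an explicit phase correction, exist as limits in time mean and are complete. In particular, the absolutely continuous part of the operator is unitarily equivalent to the Laplacian of the straight tube. The usual strong limits exist if the perturbation is moreover $o((|x|\log|x|)^{-1/2})$, and they may fail to exist if $o$ is replaced by $O$. The same statements follow for Schr\"odinger operators on the line: the theorem of Christ and Kiselev on wave operators for $L^p$ potentials, $p<2$, extends to $p=2$ in time mean, but not for strong limits.
\end{abstract}

\maketitle

\section{Introduction}

Consider the straight tube $\Omega:=\omega\times\R$, whose cross section $\omega\subset\R^2$ is a bounded Lipschitz domain, and write its points as $(y,x)$. Let $\lambda_1<\lambda_2<\cdots$ be the distinct Dirichlet eigenvalues of $\omega$, with eigenprojections $\pi_q$ and multiplicities $m_q$, and let $\psi_1$ be the normalized ground state. The Dirichlet Laplacian $H_0$ in $\Omega$ is absolutely continuous, and its spectral multiplicity at the energy $E$ is
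$$2\sum_{\lambda_q<E}m_q .$$
Each open transversal channel carries one wave in each direction.

A local twisting of the tube creates no spectrum below $\lambda_1$ \cite{EKK}, so its effect has to be sought in the continuous spectrum; see \cite{EK} for a general account. It can turn into resonances the embedded eigenvalues due to a longitudinal potential \cite{KS}. Bruneau, Miranda and Popoff \cite{BMP} found the resonances which a small, exponentially decaying twisting produces near the thresholds $\lambda_q$. Briet, Kova\v{r}\'{\i}k and Raikov \cite{BKR} proved the existence and completeness of the wave operators for regular twistings whose rate approaches a constant like $|x|^{-s}$, $s>1$. These results concern integrable perturbations. They leave open how slowly a twisting may decay without destroying the transport along the tube.

For $-\partial_x^2+V$ in one dimension, the absolutely continuous spectrum survives if $V\in L^2$ \cite{DK}, and may disappear in $L^p$, $p>2$ \cite{KLS}. Its preservation for square integrable potentials in a strip is studied in \cite{De06}. Less is known on the dynamics. Christ and Kiselev \cite{CK} constructed modified wave operators for $V\in L^1+L^p$, $p<2$; the question of the endpoint $p=2$ is discussed in \cite{DeKi}. The endpoint was reached for Dirac operators and strings \cite{De04,BD}, where all frequencies travel at the same speed. For dispersive equations, Denisov and Mohamed \cite{DM} treat oscillating potentials under an $L^2$ condition with the weight $\log^2$. Denisov and Young \cite{DY} treat Jacobi matrices under a mild addition to the Szeg\H{o} condition, with which \eqref{log} below should be compared.

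In this article the rate of twisting $\eps$ and the potential $V$ are real measurable functions of $x$ such that
\begin{equation}\label{hyp}
v:=|\eps|+|V|\in L^2(\R)\cap L^\infty(\R),\qquad \lim_{|x|\to\infty}v(x)=0 .
\end{equation}
Rotate the section at $x$ by the angle $\theta(x):=\int_0^x\eps$. The Dirichlet Laplacian of the resulting tube, plus $V$, is unitarily equivalent to the operator $H$ in $L^2(\Omega)$ defined on $H^1_0(\Omega)$ by the form
$$\fh(u,w):=\int_\Omega \nabla_yu\cdot\nabla_y\overline w+Du\,\overline{Dw}+Vu\overline w,\qquad D:=\partial_x+\eps\,\partial_\varphi ,$$
where $\partial_\varphi:=y_1\partial_{y_2}-y_2\partial_{y_1}$. With $L_q:=\pi_q\partial_\varphi\pi_q$ and $\bar V(x):=x^{-1}\int_0^xV$, we define the unitary operators
$$J(t):=e^{-it\bar V(x)}\sum_{q\ge1}e^{-\theta(x)L_q}\pi_q,\qquad W(t):=e^{itH}J(t)e^{-itH_0}.$$
The first factor in $J(t)$ is the long range phase of the potential, in the position form of \cite{Ya}. The second one rotates the polarization inside a degenerate channel. The matrices $L_q$ are real and antisymmetric, so $J(t)={\rm Id}$ when $V=0$ and the $\lambda_q$ are simple.

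We will prove in Theorem \ref{T:main} that \eqref{hyp} alone yields isometries $W_\pm$ onto the absolutely continuous subspace of $H$, with $HW_\pm=W_\pm H_0$ and
\begin{equation}\label{mean}
\lim_{T\to\infty}\frac1T\int_0^T\|W(\pm t)f-W_\pm f\|^2\,dt=0,\qquad f\in L^2(\Omega).
\end{equation}
Thus every channel survives at almost every energy, and the scattering operator $W_+^*W_-$ is unitary. The time average can be removed if
\begin{equation}\label{log}
\lim_{T\to\infty}\int_{T<|x|<2T}v^2\log(2+1/v)\,dx=0 .
\end{equation}
This condition holds if $v\in L^p$ for some $p<2$. It also holds if $\log T\int_{T<|x|<2T}v^2\to0$, as one sees by separating the sets $\{v\ge1/T\}$ and $\{v<1/T\}$, and hence if $v=o((|x|\log|x|)^{-1/2})$. For asymptotically straight tubes, the condition $s>1$ of \cite{BKR} is therefore replaced by $s>1/2$.

The logarithm is really needed. In Theorem \ref{T:counter} we construct, for every cross section which is not rotationally invariant, a smooth twisting $\eps\in L^2$ with $\eps=O((|x|\log|x|)^{-1/2})$ for which $W(t)$ has no limit. A potential can do the same. Taking $\eps=0$, we obtain in Corollary \ref{C:line} a negative answer to the endpoint question on the line, together with the positive statements that replace it. We are not aware of an earlier counterexample.

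There are three difficulties. First, the twisting is a second order perturbation which couples infinitely many channels. In Section \ref{S:red} we eliminate the closed ones, at the price of an integrable error. Second, the open channels have different speeds, so the normalized transmission matrix grows exponentially with the length at complex energies. In Section \ref{S:trans} we show that suitable minors of this matrix stay bounded; the use of a triangle in the energy plane is taken from \cite{Ki,De06}. Third, at a given time different energies are located at different points, so the solutions must be controlled along a curve in the $(x,E)$ plane. This curve is monotone, which allows a contour deformation that costs exactly one logarithm. The counterexample is a chirp tuned to the same curve. Chirps were used in \cite{MTT} to show that the multilinear expansions of Christ and Kiselev break down in $L^2$.

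\begin{remark}
Completeness refers here to the absolutely continuous subspace. Under \eqref{hyp} there may be embedded singular continuous spectrum \cite{Kis}. By \cite{KLS}, the exponent $2$ in \eqref{hyp} cannot be increased, already for $\eps=0$.
\end{remark}

\section{Preliminary reduction to the open channels}\label{S:red}

Fix $E_0\in(\lambda_n,\lambda_{n+1})$, and set $P:=\pi_1+\dots+\pi_n$, $P^\perp:={\rm Id}-P$, $N:=\operatorname{rank}P$. In this section and the next one, the constants $C,c>0$ depend only on $\omega$ and $E_0$, except in the proof of Lemma \ref{L:trace}. Scalar products are linear in the first argument. For complex $E$ near $E_0$ we introduce the following operators on $\Ran P$:
$$k:=\sum_{q\le n}k_q\pi_q,\quad k_q:=\sqrt{E-\lambda_q},\qquad \kappa:=k-\tfrac12V(x)k^{-1}=:\sum_{q\le n}\kappa_q\pi_q,$$
$$L:=P\partial_\varphi P,\qquad L_0:=\sum_{q\le n}L_q,\qquad L^\pm:=\tfrac12\big(k^{1/2}Lk^{-1/2}\pm k^{-1/2}Lk^{1/2}\big).$$

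Let $\nu>0$. We denote by $\cN_E$ the space of functions $u$ such that $e^{-\nu|x|}u\in H^1_0(\Omega)$ and $\fh(u,w)=E\langle u,w\rangle$ for all $w\in H^1_0(\Omega)$ with bounded support. The \emph{amplitude} $Z=(\alpha,\beta):\R\to(\Ran P)^2$ of $u$ is defined by
\begin{equation}\label{ampl}
Pu=e^{-\theta L_0}k^{-1/2}(\alpha+\beta),\qquad PDu=i\,e^{-\theta L_0}k^{1/2}(\alpha-\beta).
\end{equation}
The first order part of the equation for $Z$ will be
\begin{equation}\label{Q}
Q:=-\eps\,e^{\theta L_0}\begin{pmatrix}L^+-L_0&L^-\\L^-&L^+-L_0\end{pmatrix}e^{-\theta L_0}+\frac{iV}2\begin{pmatrix}0&-k^{-1}\\k^{-1}&0\end{pmatrix}.
\end{equation}
We index the four blocks of such matrices by $\pm\pm$. Note that
\begin{equation}\label{offdiag}
\|Q\|\le Cv,\qquad \pi_qQ_{++}\pi_q=0\quad(q\le n).
\end{equation}
Finally, we put $\tilde v(x)^2:=\int e^{-2\nu|s-x|}v(s)^2ds$.

\begin{lemma}\label{L:red}
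There exist $\nu,\delta_0>0$ and a closed disc $\cD$ centered at $E_0$ with the following property. Assume that
\begin{equation}\label{small}
\|v\|_{L^\infty}\le\delta_0,\qquad\|v\|_{L^2}\le1 .
\end{equation}
Then, for $E\in\cD$:
\begin{enumerate}
\item[i)] For each $x$, the map $u\mapsto Z(x)$ is an isomorphism from $\cN_E$ onto $(\Ran P)^2$, and
$$\int_x^{x+1}\big(\|P^\perp u\|_{L^2(\omega)}^2+\|P^\perp Du\|_{L^2(\omega)}^2\big)\le C\tilde v(x)^2|Z(x)|^2 .$$
\item[ii)] The amplitudes are the solutions of
\begin{equation}\label{ode}
Z'=\big(i\operatorname{diag}(\kappa,-\kappa)+Q+R\big)Z .
\end{equation}
Here $R(x,E)$ is holomorphic in $E$ and vanishes where $\eps(x)=0$. Moreover $\|R(x,E)\|\le r(x)$, with $\int_m^{m+1}r\le C\tilde v(m)^2$ for all $m\in\mathbb Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $Y=(a_0,a_1):=(Pu,PDu)$, $u^\perp:=P^\perp u$ and $z:=P^\perp Du$. The operator $B:=P\partial_\varphi P^\perp$ is bounded on $L^2(\omega)$, its adjoint is $-P^\perp\partial_\varphi P$, and $z=P^\perp Du^\perp-\eps B^*a_0$. The definition of $a_1$ and the equation tested against functions $w=Pw$ give
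\begin{equation}\label{open}
a_0'=a_1-\eps La_0-\eps Bu^\perp,\qquad a_1'=(V-k^2)a_0-\eps La_1-\eps Bz .
\end{equation}
The equation tested against $w=P^\perp w$ reads
\begin{equation}\label{closed}
\langle\nabla_yu^\perp,\nabla_yw\rangle+\langle(V-E)u^\perp,w\rangle+\langle P^\perp Du^\perp,P^\perp Dw\rangle
=\langle\eps B^*a_0,P^\perp Dw\rangle-\langle\eps a_1,Bw\rangle .
\end{equation}
Conversely, a solution of \eqref{open}--\eqref{closed} gives the solution $u=a_0+u^\perp$, with $PDu=a_1$.

Since $E_0<\lambda_{n+1}$, the left side of \eqref{closed} is coercive on $P^\perp H^1_0(\Omega)$ for $\delta_0$ small and $E$ near $E_0$. We fix $\nu$ so small that it remains coercive after conjugation by $e^{\mu(x)}$, whenever $|\mu'|\le2\nu$. By the Lax--Milgram lemma, $u^\perp$ and $z$ are then determined by $Y$, holomorphically in $E$, and
\begin{equation}\label{weighted}
\|e^\mu u^\perp\|_{H^1}+\|e^\mu z\|_{L^2}\le C\|e^\mu\eps Y\|_{L^2}.
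\end{equation}

Thus \eqref{open} takes the form $Y'=M_0Y+\mathcal VY$, where $M_0(a_0,a_1)=(a_1,-k^2a_0)$. For every $x_0$, the operator $\mathcal V$ has norm at most $C\delta_0$ on $\mathcal X:=L^2(e^{-2\nu|x-x_0|}dx)$. We take $\cD$ so small that $\|e^{xM_0}\|\le Ce^{\nu|x|/2}$ on the disc of double radius. Then $G\mapsto\int_{x_0}^xe^{(x-s)M_0}G(s)ds$ is bounded from $\mathcal X$ to $\mathcal X$, and from $\mathcal X$ to $e^{\nu|x-x_0|}L^\infty$. For $\delta_0$ small, Duhamel's formula shows that there is exactly one solution $Y\in\mathcal X$ with prescribed $Y(x_0)$. It is holomorphic in $E$, and $|Y(x)|\le Ce^{\nu|x-x_0|}|Y(x_0)|$. As a set, $\mathcal X$ does not depend on $x_0$. Using \eqref{weighted} with $\mu=-2\nu|x-x_0|$, we obtain i).

By i), the term $-\eps(Bu^\perp,Bz)(x)$ in \eqref{open} is a linear function of $Y(x)$. To estimate it on $(m,m+1)$, parametrize $\cN_E$ by $Y(m)$. Then $(Bu^\perp,Bz)$ is a holomorphic function of $E$ on the larger disc, with values in $L^2(m,m+1)$ and norm at most $C\tilde v(m)$. By Cauchy's formula, it has a version which is holomorphic for almost every $x$ and whose supremum over $\cD$ obeys the same $L^2$ bound. Multiplication by $\eps$ gives the bound on $r$. The substitution \eqref{ampl} turns the other terms of \eqref{open} into those of \eqref{ode}.
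\end{proof}

We write $\eta:=\Im E$ and $\cD^+:=\{E\in\cD;\ \eta\ge0\}$.

\begin{lemma}\label{L:S}
Assume \eqref{small}, with $\delta_0$ and $\cD$ small enough. For $x\le x'$ and $E\in\cD^+$, the scattering matrix
$$S(x,x';E):\ (\alpha(x),\beta(x'))\longmapsto(\alpha(x'),\beta(x))$$
of \eqref{ode} is well defined and holomorphic, and
\begin{equation}\label{Sbound}
\|S\|\le1+C\big(\eta+\tilde v(x)+\tilde v(x')\big)\le2 .
\end{equation}
For real $E$ it is invertible, and $\|S^{-1}\|\le2$.
\end{lemma}

\begin{proof}
Let $u\in\cN_E$ and $\mathcal F(x):=\Im\langle Du,u\rangle_{L^2(\omega)}$. Testing the equation against $\chi(x)u$, we find $\mathcal F'=-\eta\|u\|^2_{L^2(\omega)}$. By \eqref{ampl},
$$\mathcal F=|\alpha|^2-|\beta|^2+O(\eta)|Z|^2+\Im\langle P^\perp Du,P^\perp u\rangle_{L^2(\omega)} ,$$
and by \eqref{ode} the derivative of $|\alpha|^2-|\beta|^2$ is $O(\eta+v+r)|Z|^2$. Hence Lemma \ref{L:red} gives
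$$\int_x^{x+1}\mathcal F=|\alpha(x)|^2-|\beta(x)|^2+O(\eta+\tilde v(x))|Z(x)|^2 .$$
The left side is nonincreasing in $x$. Therefore the vectors ${\rm in}:=(\alpha(x),\beta(x'))$ and ${\rm out}:=(\alpha(x'),\beta(x))$ satisfy
$$|{\rm out}|^2\le|{\rm in}|^2+C\big(\eta+\tilde v(x)+\tilde v(x')\big)\big(|{\rm in}|^2+|{\rm out}|^2\big).$$
So $u\mapsto{\rm in}$ is injective on the $2N$ dimensional space $\cN_E$, and \eqref{Sbound} follows. For real $E$ the flux $\mathcal F$ is constant, and the two vectors can be exchanged.
\end{proof}

The next lemma will remove the assumption \eqref{small} and provide the completeness.

\begin{lemma}\label{L:trace}
{\rm i)} Let $H'$ be obtained from $H$ by multiplying $\eps$ and $V$ by $\one_{|x|>T_0}$. Then the wave operators of the pair $(H,H')$ exist and are complete.

{\rm ii)} Under \eqref{small}, the spectral multiplicity of $H$ in $\cD\cap\R$ is at most $2N$.
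\end{lemma}

\begin{proof}
Let $I$ be a bounded interval and $\Omega_m:=\omega\times(m,m+1)$. The Dirichlet heat kernel of the twisted tube is dominated by that of $\R^3$, and $V$ is bounded. Hence $\one_I(H)$ and $H\one_I(H)$ are Hilbert--Schmidt from $L^2(\Omega)$ to $L^2(\Omega_m)$, uniformly in $m$. By Caccioppoli's inequality, $\one_I(H)$ is uniformly Hilbert--Schmidt from $L^2(\Omega)$ to $H^1(\Omega_m)$.

The forms of $H$ and $H'$ differ only on a bounded set, so $\one_I(H)(H-H')\one_I(H')$ is trace class for every bounded $I$. The two operators have the same form domain, and are thus mutually subordinate. These are the hypotheses of Birman's theorem \cite[Theorem XI.10]{RS}, whose conclusion is i).

For ii), take $I=\cD\cap\R$ and diagonalize $H$ on $\Ran\one_I(H)=\int^\oplus\mathcal H_E\,d\mu(E)$. The injective map $u\mapsto(1+x^2)^{-1/2}u$ is Hilbert--Schmidt from this space to $H^1_0(\Omega)$. It therefore has the form $G\mapsto\int K_EG(E)\,d\mu(E)$, with $K_E$ injective for $\mu$-almost every $E$. Testing against a countable dense family of functions $w$ with bounded support, we see that $(1+x^2)^{1/2}K_E$ maps $\mathcal H_E$ into $\cN_E$ for almost every $E$. Hence $\dim\mathcal H_E\le2N$.
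\end{proof}

\section{Transmission at complex energies and transparency of the ends}\label{S:trans}

Throughout this section we assume \eqref{small}. Since $\kappa_q$ is real for real $E$ and $\partial_E\kappa_q=(2k_q)^{-1}+O(\delta_0)$, we may also assume that
\begin{equation}\label{order}
\Im\kappa_1\ge c\eta,\qquad\Im(\kappa_{q+1}-\kappa_q)\ge c\eta\qquad\text{on }\cD^+ .
\end{equation}
Fix a right endpoint $x'$. For $x\le x'$, the solutions with $\beta(x')=0$ satisfy
$$\alpha(x')=\cT(x)\alpha(x),\qquad\beta(x)=\rho(x)\alpha(x),$$
where $\cT$ and $\rho$ are blocks of $S(x,x';E)$.

Let $q\le n$ and $j:=m_1+\dots+m_{q-1}+1$. Let $e$ be a unit vector in the top exterior power of $\Ran(\pi_1+\dots+\pi_{q-1})$, with $e=1$ if $q=1$. We denote by $\Pi$ the orthogonal projection of $\Lambda^j\Ran P$ onto $e\wedge\Ran\pi_q$, and we identify this subspace with $\Ran\pi_q$. Define
$$\sigma:=\kappa_q+\sum_{p<q}m_p\kappa_p,\qquad \mathcal M(x,E):=e^{-i\int_x^{x'}\sigma}\,\Lambda^j\cT(x),\qquad A_q(x,E):=\Pi\mathcal M(x,E)\Pi .$$
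Note that $A_q(x',E)={\rm Id}$. We also set
$$b_\eta(x):=\min\Big\{1,\int_x^{x'}e^{-c\eta(s-x)}(v+r)(s)\,ds\Big\}.$$
For $x_0\le x'$ and $\eta>0$ we have
\begin{equation}\label{young}
\int_{x_0}^{x'}v\,b_\eta\le C\int_{x_0}^{x'}\big(\min\{v,v^2/\eta\}+r\big).
\end{equation}
Indeed, write $v=v_1+v_2$ with $v_1:=v\one_{v\le\eta}$. Then $v_2b_\eta\le v_2$, and Young's inequality on $(x_0,x')$ bounds $\int v_1b_\eta$ by $(c\eta)^{-1}(\|v_1\|_2^2+\eta\|v_2+r\|_1)$.

\begin{lemma}\label{L:key}
There exist a compact interval $I$ centered at $E_0$ and $\eta_0>0$, depending only on $\omega$ and $E_0$, such that
\begin{equation}\label{key}
\|\partial_xA_q(x,E)\|\le C\big(v(x)b_\eta(x)+r(x)\big),\qquad \Re E\in I,\quad0\le\eta\le\eta_0 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\|\rho\|\le2$, the Riccati equation associated with \eqref{ode} reads $\rho'=-i\kappa\rho-i\rho\kappa+O(v+r)$, with $\rho(x')=0$. By \eqref{order}, $\|\rho\|\le Cb_\eta$. Consequently $\cT(x)$ is the propagator from $x$ to $x'$ of
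$$\alpha'=(i\kappa+Q_{++}+G)\alpha,\qquad G:=R_{++}+(Q_{+-}+R_{+-})\rho,\qquad\|G\|\le C(vb_\eta+r).$$

For a matrix $M$, let $M^{(j)}$ be the derivation that it induces on $\Lambda^j\Ran P$. Then $\mathcal M(x)$ is the propagator from $x$ to $x'$ of
$$\zeta'=\big(\cK+Q_{++}^{(j)}+G^{(j)}\big)\zeta,\qquad\cK:=(i\kappa)^{(j)}-i\sigma .$$
The matrix $\cK$ is diagonal in a fixed orthonormal basis, and it vanishes on $\Ran\Pi$. By \eqref{order}, $\Re\cK\le-c\eta$ on the range of $\Pi^\perp:={\rm Id}-\Pi$. Moreover $\Pi M^{(j)}\Pi=\sum_{p<q}\operatorname{tr}(\pi_pM)+\pi_qM\pi_q$, so \eqref{offdiag} gives
\begin{equation}\label{PiQPi}
\Pi\,Q_{++}^{(j)}\,\Pi=0 .
\end{equation}
It follows that, for $\eta>0$,
$$\tfrac12(|\zeta|^2)'\le-c\eta|\Pi^\perp\zeta|^2+Cv|\zeta||\Pi^\perp\zeta|+C(vb_\eta+r)|\zeta|^2\le C\big(v^2/\eta+vb_\eta+r\big)|\zeta|^2 .$$
With \eqref{young} and \eqref{small}, this gives $\|\mathcal M\|\le e^{C/\eta}$, uniformly in $x$ and $x'$. For real $E$ we have $\|\mathcal M\|\le2^N$ by Lemma \ref{L:S}.

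Consider the isosceles triangle in $\cD^+$ with base $[E_-,E_+]:=\cD\cap\R$ and base angles $\pi/8$. In this triangle, the function
$$\phi(E):=(E-E_-)^{-2}+(E-E_+)^{-2}$$
satisfies $\Re\phi\ge c|E-E_\pm|^{-2}$, and on the two upper sides $\Re\phi\ge c/\eta$. Thus, for a large constant $C_1$, the function $e^{-C_1\phi}\mathcal M$ has norm at most $2^N$ on the boundary. For fixed $x,x'$ it is continuous on the closed triangle, so the same bound holds inside. Let $I$ be the middle half of the base, and choose $\eta_0$ such that $I+i[0,\eta_0]$ lies in the triangle. On this rectangle $\|\mathcal M\|\le C$, uniformly in $x$ and $x'$.

We now use $\partial_x\mathcal M=-\mathcal M(\cK+Q_{++}^{(j)}+G^{(j)})$. The block $A^\perp:=\Pi\mathcal M\Pi^\perp$ satisfies $\partial_xA^\perp=-A^\perp\cK+O(v+r)$ and $A^\perp(x')=0$, whence $\|A^\perp\|\le Cb_\eta$. Finally, by \eqref{PiQPi},
$$\partial_xA_q=-A_q\Pi G^{(j)}\Pi-A^\perp\big(Q_{++}^{(j)}+G^{(j)}\big)\Pi ,$$
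which proves \eqref{key}.
\end{proof}

For real $E$ we remove the free oscillations by setting
$$\tilde\alpha:=e^{-i\int_0^x\kappa}\alpha,\qquad\tilde\beta:=e^{i\int_0^x\kappa}\beta .$$
Let $0<\delta\le1$. We say that $E$ is \emph{$\delta$-transparent on $[x,x']$} if every solution of \eqref{ode} satisfies
$$|\tilde\alpha(x)-\tilde\alpha(x')|\le\delta|Z(x')| .$$
By \eqref{Sbound}, we then also have $|Z(x)|\le5|Z(x')|$. Put $\Sigma(x_0):=\sum_{m\ge x_0-1}\tilde v(m)^2$, which tends to $0$ as $x_0\to+\infty$.

\begin{proposition}\label{P:transp}
For every $\delta\in(0,1]$ there exists $\delta'>0$, depending only on $\delta$, $\omega$ and $E_0$, such that the following holds if $\Sigma(x_0)\le\delta'$ and $x'\ge x_0$.
\begin{enumerate}
\item[i)] For each $x\in[x_0,x']$, all $E\in I$ outside a set of measure at most $\delta$ are $\delta$-transparent on $[x,x']$.
\item[ii)] Assume in addition that $\int_{x_0}^{x'}v^2\log(2+1/v)\le\delta'$, and let $X:I\to[x_0,x']$ be nondecreasing. Then all $E\in I$ outside a set of measure at most $\delta$ are $\delta$-transparent on $[X(E),x']$.
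\end{enumerate}
\end{proposition}

\begin{proof}
Write $I=[E_1,E_2]$ and $\varpi(E):=(E-E_1)(E_2-E)$. In case i), let $X$ be the constant $x$. By Fubini's theorem,
$$\mathcal I:=\int_I\varpi(E)\big({\rm Id}-A_q(X(E),E)\big)dE=\int_{x_0}^{x'}ds\int_{\{X\le s\}}\varpi(E)\,\partial_sA_q(s,E)\,dE .$$
Since $X$ is monotone, $\{X\le s\}$ is an interval. We replace it by the three other sides of the rectangle of height $\eta_0$ built on it. The bound \eqref{key} depends on $E$ only through $\eta$, so we can integrate first in $s$ and use \eqref{young}. The top side contributes at most $C\Sigma(x_0)$.

In case i), the vertical sides lie above $E_1$ and $E_2$, where $|\varpi|\le C\eta$. Hence
$$\|\mathcal I\|\le C\Sigma(x_0)+C\int_0^{\eta_0}\eta\int_{x_0}^{x'}(v^2/\eta+r)\,ds\,d\eta\le C\delta' .$$
In case ii), we use $|\varpi|\le C$ and $\int_0^{\eta_0}\min\{v,v^2/\eta\}\,d\eta\le Cv^2\log(2+1/v)$. Again $\|\mathcal I\|\le C\delta'$.

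For real $E$, \eqref{Sbound} gives $\|S\|\le1+C\sqrt{\delta'}$, and thus $\|A_q\|\le1+C\sqrt{\delta'}$. Therefore, in Hilbert--Schmidt norm,
$$\|{\rm Id}-A_q\|_2^2\le2\Re\operatorname{tr}({\rm Id}-A_q)+C\sqrt{\delta'} .$$
We conclude that $\int_I\varpi\,\|{\rm Id}-A_q(X(E),E)\|_2^2\,dE\le C\sqrt{\delta'}$. So, for $\delta'$ small, all the $A_q$ are as close to ${\rm Id}$ as we wish, outside a set of measure $\delta$.

It remains to deduce the transparency. With $x=X(E)$, the first row of $S$ gives
$$e^{-i\int_x^{x'}\kappa}\alpha(x')=\tau\alpha(x)+\rho_1\beta(x'),$$
where $\|(\tau,\rho_1)\|\le1+C\sqrt{\delta'}$ and $A_q=\Pi(\Lambda^j\tau)\Pi$. We claim that $(\tau,\rho_1)$ is close to $({\rm Id},0)$. By compactness, it suffices to prove that $\|(\tau,\rho_1)\|\le1$ and $A_q={\rm Id}$ for all $q$ imply $(\tau,\rho_1)=({\rm Id},0)$. If $\tau$ is the identity on $\Ran(\pi_1+\dots+\pi_{q-1})$, then $A_q=\pi_q\tau\pi_q$. As $\tau$ is a contraction, it is then the identity on $\Ran\pi_q$. By induction $\tau={\rm Id}$, and $\tau\tau^*+\rho_1\rho_1^*\le{\rm Id}$ gives $\rho_1=0$. Solving the last display for $\alpha(x)$ ends the proof.
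\end{proof}

\section{Existence and completeness of the wave operators}\label{S:wave}

We keep $E_0$, $I$ and the assumption \eqref{small}. Let $q\le n$, let $\psi\in\Ran\pi_q$ be a unit vector, and set
$$\Xi=[\xi_-,\xi_+]:=\{\xi>0;\ \lambda_q+\xi^2\in I\} .$$
We always write $E=\lambda_q+\xi^2$. Take $f=\psi\otimes g$, where the unitary Fourier transform $\hat g$ is smooth and supported in the interior of $\Xi$. From now on, constants may depend on $g$. It is classical that
\begin{equation}\label{free}
\|e^{-itH_0}f-\psi\otimes g_t\|\to0\quad(t\to+\infty),\qquad g_t(x):=(2it)^{-1/2}e^{ix^2/4t-it\lambda_q}\,\hat g(x/2t).
\end{equation}
We put $\Phi_t:=J(t)(\psi\otimes g_t)$. This function is supported in $\omega\times2t\Xi$.

For $b>0$, let $H_b$ be the operator with coefficients $\eps\one_{[-b,b]}$ and $V\one_{[-b,b]}$. The truncation only decreases $v$, so all the previous estimates hold for $H_b$, uniformly in $b$. By Lemma \ref{L:S}, for $\xi\in\Xi$ there is a unique solution $\Psi_\xi\in\cN_E$ of the truncated problem with
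\begin{equation}\label{Psi}
\tilde\alpha(b)=\xi^{1/2}\psi,\qquad\beta(-b)=0 .
\end{equation}
It is smooth in $\xi$, and $|Z(b)|\le C$. For $G$ smooth and supported inside $\Xi$, set
$$U_bG:=(2\pi)^{-1/2}\int G(\xi)\Psi_\xi\,d\xi .$$

For $|x|\ge b$, the function $P\Psi_\xi$ is a sum of plane waves, and by \eqref{closed} $P^\perp\Psi_\xi$ is a smooth function of $\xi$ with values in $H^1_0(\Omega)$. Integrating by parts in $\xi$, we see that $U_bG\in H^1_0(\Omega)$. Hence $H_bU_bG=U_b(EG)$ and $e^{-itH_b}U_bG=U_b(e^{-itE}G)$. Let $t\to+\infty$ in the last expression. The closed channels and the region $|x|\le b$ contribute $o(1)$ in norm, by the Riemann--Lebesgue lemma. So do the incoming plane waves, whose phases are not stationary. By \eqref{Psi} there remains a single outgoing wave, whose norm tends to $\|G\|$. Thus $U_b$ extends to an isometry from $L^2(\Xi)$ to $L^2(\Omega)$. We will study
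$$F_{t,b}(\xi):=(U_b^*e^{itH_b}\Phi_t)(\xi)=(2\pi)^{-1/2}e^{itE}\langle\Phi_t,\Psi_\xi\rangle,\qquad\|F_{t,b}\|_{L^2(\Xi)}\le\|g\| .$$
The next lemma says that $F_{t,b}(\xi)$ sees $\Psi_\xi$ only at the classical position $2\xi t$.

\begin{lemma}\label{L:class}
For every $\delta>0$ there exists $t_0$ such that, for $t\ge t_0$ and $b\ge2\xi_+t$, the amplitude of $\Psi_\xi$ satisfies
$$\big|F_{t,b}(\xi)-\xi^{-1/2}\langle\psi,\tilde\alpha(2\xi t)\rangle\,\hat g(\xi)\big|\le\delta\big(1+|Z(2\xi t)|\big)$$
for all $\xi\in\Xi$ outside a set of measure at most $\delta$.
\end{lemma}

\begin{proof}
All the symbols $o(\cdot)$ refer to $t\to\infty$ and are uniform in $b$. Since $v\in L^2$, we have $\|v\|_{L^2(2t\Xi)}=o(1)$, and $\bar V=o(t^{-1/2})$ on $2t\Xi$.

We first localize in space. Let $M$ be the multiplication by $\lambda_q+x^2/4t^2$, and $\Phi^s:=e^{-isM}\Phi_t$ for $s\in\R$. Using $|g_t|\le Ct^{-1/2}$ and $\bar V'=(V-\bar V)/x$, we get
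$$\Big\|D\Phi^s-\frac{ix}{2t}\Phi^s\Big\|+\|V\Phi^s\|\le C\frac{|s|}t+o(t^{-1/2}),$$
with a last term independent of $s$. The operator $D$ is antisymmetric on $H^1_0(\Omega)$, so one integration by parts gives
$$|\fh(\Phi^s,w)-\langle M\Phi^s,w\rangle|\le\Big(C\frac{|s|}t+o(t^{-1/2})\Big)\|w\|_{H^1},\qquad w\in H^1_0(\Omega).$$
On the support of $\Phi^s$, the coefficients of $H_b$ are those of $H$. We take $w=U_b(e^{-isE}G)$, for which $\|w\|_{H^1}\le C\|G\|$. The left side is then the modulus of $\partial_s\langle\Phi^s,w\rangle$. Hence
\begin{equation}\label{duh}
\|e^{isE}U_b^*\Phi^s-U_b^*\Phi_t\|_{L^2(\Xi)}\le Cs^2/t+|s|\,o(t^{-1/2}).
\end{equation}

Fix $\chi\in C_0^\infty(\R)$ with $\chi(0)=1$, and write $\chi(\lambda)=\int e^{i\lambda\varsigma}\check\chi(\varsigma)\,d\varsigma$. For a large parameter $K$, we put $s=\varsigma\sqrt t/K$ in \eqref{duh} and integrate against $\check\chi$. With $\chi_\xi(x):=\chi\big(\sqrt t\,(\xi^2-x^2/4t^2)/K\big)$, we obtain
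\begin{equation}\label{loc}
\big\|F_{t,b}-(2\pi)^{-1/2}e^{itE}\langle\chi_\xi\Phi_t,\Psi_\xi\rangle\big\|_{L^2(\Xi)}\le CK^{-2}+o(1).
\end{equation}
The function $\chi_\xi g_t$ is supported in $\Delta_\xi:=\{x\in2t\Xi;\ |x-2\xi t|\le CK\sqrt t\}$, and its $L^1$ norm is at most $CK$.

Next we freeze the amplitudes. The factors $e^{-\theta L_q}$ in $J(t)$ and in \eqref{ampl} cancel, so that
$$\langle\chi_\xi\Phi_t,\Psi_\xi\rangle=\xi^{-1/2}\int\chi_\xi g_t\,e^{-it\bar V}\Big(e^{-i\xi x+ix\bar V/2\xi}\langle\psi,\tilde\alpha\rangle+e^{i\xi x-ix\bar V/2\xi}\langle\psi,\tilde\beta\rangle\Big)dx .$$
For fixed $K$ we have $t\bar V-x\bar V/2\xi=o(1)$ on $\Delta_\xi$. Let $m(\xi):=\int_{\Delta_\xi}(v+r)$. Then
$$\int_\Xi m(\xi)\,d\xi\le CKt^{-1/2}\int_{2t\Xi}(v+r)=o(1),$$
so $m\to0$ in measure. On $\Delta_\xi$, the function $x\bar V=\int_0^xV$ varies by at most $m(\xi)$. If $m(\xi)\le1$, then $\tilde\alpha$ and $\tilde\beta$ vary there by at most $Cm(\xi)|Z(2\xi t)|$, by \eqref{ode} and Gronwall's lemma. We may thus replace these three functions by their values at $2\xi t$, with an error $CK(m(\xi)+o(1))|Z(2\xi t)|$.

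Two explicit integrals are left. An integration by parts gives $\int\chi_\xi g_te^{i\xi x}dx=o(1)$. The substitution $x=2\xi t+\sqrt t\,z$ gives, uniformly in $\xi$,
$$\frac{e^{itE}}{\sqrt{2\pi}}\int\chi_\xi g_te^{-i\xi x}dx=\frac{\hat g(\xi)}{\sqrt{4\pi i}}\int\chi\Big(-\frac{\xi z}K\Big)e^{iz^2/4}dz+o(1)=\hat g(\xi)+O(K^{-2})+o(1).$$
In view of \eqref{loc}, the lemma follows by choosing first $K$ and then $t_0$.
\end{proof}

\begin{theorem}\label{T:main}
Let $\eps$ and $V$ satisfy \eqref{hyp}.
\begin{enumerate}
\item[i)] There exist isometries $W_\pm$ of $L^2(\Omega)$ for which \eqref{mean} holds. They satisfy $e^{isH}W_\pm=W_\pm e^{isH_0}$, and their range is the absolutely continuous subspace of $H$. In particular, the absolutely continuous part of $H$ is unitarily equivalent to $H_0$.
\item[ii)] If moreover \eqref{log} holds, then $W(t)\to W_\pm$ strongly as $t\to\pm\infty$.
\end{enumerate}
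\end{theorem}

\begin{proof}
Complex conjugation exchanges $W(t)$ and $W(-t)$. The reflection $x\mapsto-x$ replaces $(\eps,V)$ by $(-\eps(-\cdot),V(-\cdot))$ and is compatible with $J(t)$. As $E_0$, $q$ and $\psi$ vary, the functions $f$ considered above and their reflections span a dense subspace. Since $W(t)$ is unitary, it suffices to prove the convergence for one such $f$ and for $t\to+\infty$.

Assume first \eqref{small}. We have
\begin{equation}\label{dist}
\|e^{itH_b}\Phi_t-U_b\hat g\|^2=2\Re\langle\hat g-F_{t,b},\hat g\rangle .
\end{equation}
Let $\mathcal B_t$ be the set of $\xi\in\Xi$ for which $E$ is not $\delta$-transparent on $[2\xi t,b]$ for the truncated system. By \eqref{Psi}, Lemma \ref{L:class} and the bound $\|F_{t,b}\|\le\|g\|$, the quantity \eqref{dist} is at most $C(\delta+|\mathcal B_t|)^{1/2}$ for $t\ge t_0$ and $b\ge2\xi_+t$. We apply Proposition \ref{P:transp}.i for each fixed $x$, and change variables from $(t,\xi)$ to $(2\xi t,\xi)$. This gives $\int_T^{2T}|\mathcal B_t|\,dt\le C\delta T$ for $T$ large and $b\ge4\xi_+T$. Therefore
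\begin{equation}\label{meanb}
\lim_{T\to\infty}\ \limsup_{b\to\infty}\ \frac1T\int_T^{2T}\|e^{itH_b}\Phi_t-U_b\hat g\|^2dt=0 .
\end{equation}

If \eqref{log} holds, we apply Proposition \ref{P:transp}.i on $[2\xi_+t,b]$, and Proposition \ref{P:transp}.ii with $x_0=2\xi_-t$, $x'=2\xi_+t$ and the increasing function $X(E)=2\xi t$. Both are used with $\delta/6$ in place of $\delta$. Together they give $|\mathcal B_t|\le C\delta$ for every large $t$, and so
\begin{equation}\label{strongb}
\lim_{t\to\infty}\ \limsup_{b\to\infty}\ \|e^{itH_b}\Phi_t-U_b\hat g\|=0 .
\end{equation}

As $b\to\infty$, the coefficients of $H_b$ converge uniformly to those of $H$, so $e^{itH_b}\to e^{itH}$ strongly. Let $W_+f$ be a weak limit point of $U_b\hat g$. By \eqref{free}, \eqref{meanb} and the weak lower semicontinuity of the norm, $T^{-1}\int_T^{2T}\|W(t)f-W_+f\|^2dt\to0$. Summing over dyadic intervals, we get \eqref{mean}. In particular $W_+f$ does not depend on the limit point, is linear in $f$, and has the norm of $f$. In the same way, \eqref{strongb} gives $W(t)f\to W_+f$.

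Since $\bar V\to0$ at infinity, $(J(t)-J(t+s))e^{-i(t+s)H_0}f\to0$ for fixed $s$. Hence $e^{isH}W(t)e^{-isH_0}f-W(t+s)f\to0$, which gives the intertwining relation. It implies that $W_+f$ has the same spectral measure as $f$, and is thus absolutely continuous.

We now drop \eqref{small}. Choose $T_0$ such that the operator $H'$ of Lemma \ref{L:trace} satisfies \eqref{small}, and mark with a prime the objects attached to it. For $x>T_0$, the differences $\theta-\theta'=:c_1$ and $x(\bar V-\bar V')=:c_2$ are constant. Therefore, by \eqref{free},
$$W(t)f=e^{itH}e^{-itH'}\,W'(t)f'+o(1),\qquad f':=e^{-c_1L_q}\psi\otimes g',\qquad\widehat{g'}:=e^{-ic_2/2\xi}\hat g .$$
By the first part of the proof, $W'(t)f'$ converges, in the mean or strongly, to an absolutely continuous vector of $H'$. On this vector $e^{itH}e^{-itH'}$ converges, by Lemma \ref{L:trace}.i. This proves the existence of $W_+$, and the intertwining relation follows as before.

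Finally, by Lemma \ref{L:trace}, the absolutely continuous part of $H$ has multiplicity at most $2N$ near $E_0$, while $H_0$ has multiplicity exactly $2N$ there. An intertwining isometry acts fiberwise in the spectral representations, so almost all its fibers near $E_0$ are unitary. Below $\lambda_1$ there is no absolutely continuous spectrum, since $H'\ge\lambda_1-\sup_{|x|>T_0}|V|$ and $T_0$ is arbitrary. The thresholds form a null set, and the completeness follows.
\end{proof}

\section{Failure of the strong limit}\label{S:counter}

We now show that the time average in Theorem \ref{T:main}.i cannot be removed, and that the limit in \eqref{log} cannot be replaced by boundedness.

\begin{theorem}\label{T:counter}
Suppose that $\omega$ is not invariant under the rotations about the origin, and let $V=0$. There exists $\eps\in C^\infty(\R)\cap L^2(\R)$, supported in $[2,\infty)$, such that $\int_0^x\eps$ converges as $x\to+\infty$,
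$$|\eps(x)|\le C(x\log x)^{-1/2},$$
and, for some $f\in\psi_1\otimes L^2(\R)$, $W(t)f=e^{itH}e^{-itH_0}f$ has no weak limit as $t\to+\infty$.

For any $\omega$ and for $\eps=0$, there exists a potential $V$ with the same properties as the twisting above, for which neither $W(t)$ nor $e^{itH}e^{-itH_0}$ has a weak limit on $\psi_1\otimes L^2(\R)$.
\end{theorem}

\begin{proof}
We treat both cases together, with $q=1$, $\psi=\psi_1$ and $\xi=k_1$. In the first case $\partial_\varphi\psi_1\ne0$, since otherwise the extension of $\psi_1$ by zero, and hence $\omega$, would be rotationally invariant. As $L_1=0$, there is $p\ge2$ with $\pi_p\partial_\varphi\psi_1\neq0$. In the second case we take $p=1$. Let $n=p$, and set
$$\ell(\xi):=k_1+k_p,\qquad
\mu(\xi):=\begin{cases}\dfrac{(k_1-k_p)^2}{16k_1k_p}\,\|\pi_p\partial_\varphi\psi_1\|^2&\text{in the first case},\\[2mm](4k_1)^{-2}&\text{in the second case}.\end{cases}$$
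Note that $\ell'\ge1$ and $\mu>0$. The functions $k_1,\dots,k_n$ are analytic and linearly independent. We can thus choose $E_0\in(\lambda_n,\lambda_{n+1})$ at which $\ell$ differs from all the $k_i-k_l$, and from all the $k_i+k_l$ with $\{i,l\}\ne\{1,p\}$. We shrink $I$ so that the range of each of these functions on $\Xi$ is disjoint from $\ell(\Xi)$.

Choose $c_*>0$ such that $c_*\mu/4\ell'=\pi$ at $E_0$, and $g\neq0$ such that
\begin{equation}\label{cos}
\cos(c_*\mu/4\ell')\le0\quad\text{on }\supp\hat g .
\end{equation}
Let $\zeta$ be real, smooth, supported in the interior of $\Xi$, and equal to $1$ near $\supp\hat g$. We define $\eps$, respectively $V$, as
$$\sum_{j\ge j_0}\gamma_j\,\zeta(x/2t_j)\cos\Theta_j(x),\qquad t_j:=e^{j^2},\quad\gamma_j^2:=\frac{c_*}{t_j\log t_j},\quad\Theta_j'(x):=\ell(x/2t_j)+t_j^{-1/8}.$$
The pointwise bound is clear, and $\sum\gamma_j^2t_j<\infty$. For $j_0$ large, the blocks $2t_j\Xi$ are disjoint and \eqref{small} holds. An integration by parts shows that the integral of the $j$-th term over any interval is $O(\gamma_j)$. Hence the primitive converges.

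We drop the index $j$ and let $j\to\infty$. We solve \eqref{ode} for $H_b$, $b\ge2\xi_+t$, on the interval $[2\xi t,2\xi_+t]$, where $\xi\in\supp\hat g$. A matrix function is called negligible if its $L^1$ norm on this interval tends to zero, uniformly in $\xi$ and $b$. This is the case for $R$ and for all the terms $O(\gamma^2+\gamma/t)$.

On the block, $\theta$ and $\int_0^xV$ are constant up to $O(\gamma)$. So, up to negligible terms, the matrix of the equation for $(\tilde\alpha,\tilde\beta)$ is a finite sum of terms $\gamma\zeta e^{i\phi(x)}M$. Here $M$ is bounded and independent of $x$, and $\phi=\pm\Theta+(\pm k_i\pm k_l)x$. By the choice of $I$ we have $|\phi'|\ge c$, except for the phases $\pm\phi_0$, where $\phi_0:=\Theta-\ell(\xi)x$. For the latter,
$$d(x):=\phi_0'(x)=\ell(x/2t)-\ell(\xi)+t^{-1/8}\ge t^{-1/8},\qquad|d'|\le C/t .$$
Let $G_1=O(\gamma)$ be the sum of the matrices $\gamma\zeta e^{i\phi}M/i\phi'$ over the phases other than $\pm\phi_0$. The substitution $(\tilde\alpha,\tilde\beta)=({\rm Id}+G_1)Z_1$ removes the corresponding terms, with errors $O(\gamma^2+\gamma/t)$. By \eqref{Q}, what remains is
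$$Z_1'=(Q_1+\text{negligible})Z_1,\qquad Q_1:=\gamma\zeta\begin{pmatrix}0&e^{i\phi_0}\Gamma\\e^{-i\phi_0}\Gamma^*&0\end{pmatrix}.$$
In the first case, $\Gamma$ is the self-adjoint matrix $-\frac12(\pi_1L^-\pi_p+\pi_pL^-\pi_1)$ conjugated by a constant value of $e^{\theta L_0}$. In the second case, it is a number of modulus $1/4k_1$. In both cases $\Gamma\Gamma^*\psi_1=\mu\psi_1$.

Next we substitute $Z_1=({\rm Id}+G_2)Z_2$, with
$$G_2:=\frac{\gamma\zeta}{id}\begin{pmatrix}0&e^{i\phi_0}\Gamma\\-e^{-i\phi_0}\Gamma^*&0\end{pmatrix}=O(\gamma t^{1/8}).$$
The terms $G_2'-Q_1=O(\gamma t^{-3/4})$ and $G_2Q_1G_2=O(\gamma^3t^{1/4})$ are negligible. Hence
$$Z_2'=(Q_1G_2+\text{negligible})Z_2,\qquad Q_1G_2=\frac{i\gamma^2\zeta^2}{d}\operatorname{diag}(\Gamma\Gamma^*,-\Gamma^*\Gamma).$$
The matrix $Q_1G_2$ generates a unitary flow, so the negligible terms change the propagator by $o(1)$. Moreover
$$\int_{2\xi t}^{2\xi_+t}\frac{\gamma^2\zeta^2}{d}\,dx=2t\gamma^2\Big(\frac{\log t}{8\ell'(\xi)}+O(1)\Big)\longrightarrow\frac{c_*}{4\ell'(\xi)} .$$
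We conclude that $|Z(2\xi t)|\le C|Z(2\xi_+t)|$ and
$$\tilde\alpha(2\xi t)=e^{-ic_*\Gamma\Gamma^*/4\ell'}\,\tilde\alpha(2\xi_+t)+o(1)\,|Z(2\xi_+t)| .$$

We apply this to $\Psi_\xi$. By Proposition \ref{P:transp}.i, outside a set of $\xi$ whose measure tends to zero, $\tilde\alpha(2\xi_+t)=\xi^{1/2}\psi_1+o(1)$ and $|Z(2\xi_+t)|\le C$. Lemma \ref{L:class} then shows that $F_{t_j,b}\to e^{ic_*\mu/4\ell'}\hat g$ in measure on $\supp\hat g$, uniformly in $b$. Since $\|F_{t_j,b}\|\le\|g\|$, we can pass to the limit in $\langle F_{t_j,b},\hat g\rangle=\langle e^{it_jH_b}\Phi_{t_j},U_b\hat g\rangle$. Letting first $b\to\infty$ and using \eqref{cos}, we find
$$\lim_{j\to\infty}\Re\langle W(t_j)f,W_+f\rangle=\int\cos(c_*\mu/4\ell')\,|\hat g|^2d\xi\le0 .$$
By \eqref{mean}, the only possible weak limit of $W(t)f$ is $W_+f\ne0$. So there is none.

In the first case, $J(t)$ is the identity on $\psi_1\otimes L^2(\R)$. In the second case, \eqref{free} gives $J(t)e^{-itH_0}f=e^{-itH_0}(\psi_1\otimes g_1)+o(1)$, where $\hat g_1:=e^{-\frac i{2\xi}\int_0^\infty V}\hat g$. Hence $e^{itH}e^{-itH_0}$ has no weak limit either.
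\end{proof}

We end with the Schr\"odinger operator on the line, for which we use the usual form of the modified dynamics. Let $D_x:=-i\partial_x$.

\begin{corollary}\label{C:line}
Let $V\in L^2(\R)$ be real, $h:=D_x^2+V$, and
$$w(t):=e^{ith}\exp\Big(-itD_x^2-\frac i{2D_x}\int_0^{2tD_x}V\Big).$$
As $t\to\pm\infty$, $w(t)$ converges in the sense of \eqref{mean} to an intertwining isometry onto the absolutely continuous subspace of $h$. The convergence is strong if $v=|V|$ satisfies \eqref{log}. There is a smooth $V\in L^2$ with $V=O((|x|\log|x|)^{-1/2})$ for which $w(t)$ has no weak limit as $t\to+\infty$.
\end{corollary}

\begin{proof}
Suppose first that $V$ is bounded and tends to zero. For $\eps=0$, the restriction of $W(t)$ to $\psi_1\otimes L^2(\R)$ is $e^{ith}e^{-it\bar V(x)}e^{-itD_x^2}$. With $\mathfrak m_t(\xi):=e^{-it\bar V(2t\xi)}$ we have $w(t)=e^{ith}e^{-itD_x^2}\mathfrak m_t(D_x)$ and
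$$e^{itD_x^2}e^{-it\bar V(x)}e^{-itD_x^2}=e^{-ix^2/4t}\,\mathfrak m_t(D_x)\,e^{ix^2/4t}.$$
Let $\hat g\in C_0^\infty(\R\setminus\{0\})$. On its support $|\mathfrak m_t'(\xi)|\le C|t|(|V|+|\bar V|)(2t\xi)$, so $\|x\,\mathfrak m_t(D_x)g\|=o(|t|^{1/2})$. The two factors $e^{\pm ix^2/4t}$ may therefore be dropped, and the restriction of $W(t)$ differs from $w(t)$ by a term which tends strongly to zero. It remains to apply Theorems \ref{T:main} and \ref{T:counter}.

For a general $V\in L^2$, choose a bounded function $l>0$ tending to zero so slowly that $\int V^2/l<\infty$. Then $V_1:=V\one_{|V|>l}$ is integrable, and the previous case applies to $V_2:=V-V_1$. The resolvents of $h$ and $D_x^2+V_2$ differ by a trace class operator, so the wave operators of this pair exist and are complete \cite[Theorem XI.9]{RS}. The factor of the modified dynamics due to $V_1$ converges strongly to a unitary function of $D_x$. The chain rule concludes the proof.
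\end{proof}

\begin{remark}
The coupling constants $\|\pi_p\partial_\varphi\psi_1\|^2$ which produce the phase in Theorem \ref{T:counter} are those which enter the position of the resonance near $\lambda_1$ in \cite{BMP}. There the channel $p$ is closed, and its contribution is bounded by the square of the $L^2$ norm of the twisting. Here it is open and almost resonant at every point of the wave packet, and this is the origin of the additional logarithm.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BD} R. Bessonov and S. Denisov, \emph{Szeg\H{o} condition, scattering, and vibration properties of Krein strings}, Invent. Math. 234 (2023).

\bibitem{BKR} Ph. Briet, H. Kova\v{r}\'{\i}k and G. Raikov, \emph{Scattering in twisted waveguides}, J. Funct. Anal. 266 (2014), arXiv:1109.2111.

\bibitem{BMP} V. Bruneau, P. Miranda and N. Popoff, \emph{Resonances near thresholds in slightly twisted waveguides}, Proc. Amer. Math. Soc. 146 (2018).

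\bibitem{CK} M. Christ and A. Kiselev, \emph{Scattering and wave operators for one-dimensional Schr\"odinger operators with slowly decaying nonsmooth potentials}, Geom. Funct. Anal. 12 (2002).

\bibitem{DK} P. Deift and R. Killip, \emph{On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials}, Comm. Math. Phys. 203 (1999).

\bibitem{De04} S. Denisov, \emph{On the existence of wave operators for some Dirac operators with square summable potential}, Geom. Funct. Anal. 14 (2004).

\bibitem{De06} S. Denisov, \emph{On the preservation of absolutely continuous spectrum for Schr\"odinger operators}, J. Funct. Anal. 231 (2006).

\bibitem{DeKi} S. Denisov and A. Kiselev, \emph{Spectral properties of Schr\"odinger operators with decaying potentials}, Proc. Sympos. Pure Math. 76, Part 2, Amer. Math. Soc., 2007.

\bibitem{DM} S. Denisov and L. Mohamed, \emph{Generalizations of Menchov--Rademacher theorem and existence of wave operators in Schr\"odinger evolution}, Canad. J. Math. 73 (2021).

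\bibitem{DY} S. Denisov and G. Young, \emph{Wave operators for Jacobi matrices}, preprint.

\bibitem{EKK} T. Ekholm, H. Kova\v{r}\'{\i}k and D. Krej\v{c}i\v{r}\'{\i}k, \emph{A Hardy inequality in twisted waveguides}, Arch. Ration. Mech. Anal. 188 (2008).

\bibitem{EK} P. Exner and H. Kova\v{r}\'{\i}k, \emph{Quantum Waveguides}, Springer, 2015.

\bibitem{Ki} R. Killip, \emph{Perturbations of one-dimensional Schr\"odinger operators preserving the absolutely continuous spectrum}, Int. Math. Res. Not. (2002), no. 38.

\bibitem{Kis} A. Kiselev, \emph{Imbedded singular continuous spectrum for Schr\"odinger operators}, J. Amer. Math. Soc. 18 (2005).

\bibitem{KLS} A. Kiselev, Y. Last and B. Simon, \emph{Modified Pr\"ufer and EFGP transforms and the spectral analysis of one-dimensional Schr\"odinger operators}, Comm. Math. Phys. 194 (1998).

\bibitem{KS} H. Kova\v{r}\'{\i}k and A. Sacchetti, \emph{Resonances in twisted quantum waveguides}, J. Phys. A 40 (2007), arXiv:0710.1987.

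\bibitem{MTT} C. Muscalu, T. Tao and C. Thiele, \emph{A counterexample to a multilinear endpoint question of Christ and Kiselev}, Math. Res. Lett. 10 (2003).

\bibitem{RS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics III: Scattering Theory}, Academic Press, 1979.

\bibitem{Ya} D. Yafaev, \emph{Wave operators for the Schr\"odinger equation}, Theoret. and Math. Phys. 45 (1980).

\end{thebibliography}
\end{document}
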